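\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\allowdisplaybreaks[1]

\begin{document}

\title{The optimal range of regularity for minimizers\\ of double phase functionals with variable exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study local minimizers $u:\Omega\subset\R^n\to\R^N$ of
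\[
\int\big(|Du|^{p(x)}+a(x)|Du|^{q(x)}\big)\,dx ,
\]
where $p,q$ are H\"older continuous and $0\le a\in C^{0,\alpha}$. With no a priori assumption on $u$, we show that $Du$ is locally H\"older continuous if, near the zeros of $a$,
\[
q\le p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}\qquad\text{and}\qquad (n-1-p)\,q\le (n-1+\alpha)\,p .
\]
If either inequality fails, there are irregular minimizers. For $N=1$ this identifies the range of regularity completely. For $N\ge2$ we have to exclude the borderline case $q=p+\alpha$, $p<n$, in which we obtain only partial regularity.
\end{abstract}

\section{Introduction and main theorem}

This paper concerns the double phase functional with variable exponents
\[
\F(u,D):=\int_D F(x,|Du|)\,dx,\qquad F(x,t):=t^{p(x)}+a(x)t^{q(x)},
\]
for maps $u:\Omega\to\R^N$, where $\Omega\subset\R^n$ is a bounded domain, $n\ge2$ and $N\ge1$. We ask for which exponents every local minimizer has a H\"older continuous gradient, when nothing is known about it except that its energy is finite.

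Integrands whose growth depends on the point go back to Zhikov \cite{Z86,Z95}, and belong to Marcellini's class of $(p,q)$-growth functionals \cite{Mar}. In that class minimizers can be unbounded \cite{Gia,Mar}. Hirsch and Sch\"affner \cite{HS} proved local boundedness of scalar minimizers under the optimal condition $\frac1p-\frac1q\le\frac1{n-1}$. For the energy $|Du|^{p(x)}$ with a H\"older continuous exponent, $C^{1,\gamma}$-regularity is due to Coscia and Mingione \cite{CosM}.

The regularity theory for double phase functionals with constant exponents and $a\in C^{0,\alpha}$ was founded by Colombo and Mingione \cite{CM1,CM2} and by Baroni, Colombo and Mingione \cite{BCM}. Scalar minimizers are of class $C^{1,\gamma}_\loc$ if $q/p\le1+\alpha/n$, and also if $q\le p+\alpha$ and they are \emph{assumed} to be bounded. Vectorial results are given in \cite{CM1,CM2} under the corresponding strict inequalities.

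For variable exponents $p,q\in C^{0,\sigma}$, Ragusa and Tachikawa \cite{RT} proved $C^{1,\gamma}_\loc$-regularity of vectorial minimizers under the condition
\begin{equation}\label{RT}
\sup_\Omega\frac{q(x)}{p(x)}<1+\frac{\min\{\alpha,\sigma\}}{n}.
\end{equation}
In the scalar case H\"ast\"o and Ok \cite{HO22,HO23} allow $q(x)/p(x)\le1+\alpha/n$, and $q(x)\le p(x)+\alpha$ for bounded minimizers. Very recently \cite{HO26} they reached the range
\[
n<p<q<p+\alpha\,\frac{p-1}{n-1}
\]
for $N=1$ and constant exponents. Their density theorem includes the endpoint, but their regularity theorem does not.

In the opposite direction, Balci, Diening and Surnachev \cite{BDS}, extending \cite{Z95,ELM,FMM}, found Lavrentiev gaps whenever $q>p+\alpha\max\{1,\frac{p-1}{n-1}\}$. There is no gap for $q\le p+\alpha$ \cite{BGS}. This leaves the question of what happens to minimizers not known to be bounded when $p(1+\alpha/n)<q\le p+\alpha$. We show that a second threshold appears there.

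\medskip
We assume that, for some $\sigma\in(0,1]$,
\begin{equation}\label{H1}
p,q,a\in C^{0,\sigma}(\Omega),\qquad 1<p_0\le p(x)\le q(x)\le q_0<\infty,\qquad a(x)\ge0,
\end{equation}
and that, for some $\alpha>0$ and $L\ge1$,
\begin{equation}\label{H2}
a(x)\le L\big(a(y)+|x-y|^\alpha\big)\qquad\text{for all }x,y\in\Omega .
\end{equation}
Every nonnegative $a\in C^{0,\alpha}(\Omega)$, $\alpha\le 1$, satisfies \eqref{H2}. This form of the hypothesis, taken from \cite{BCDM}, also allows $\alpha>1$. Put $Z:=\{x\in\Omega: a(x)=0\}$. Our conditions on the exponents are
\begin{align}
q(x)&\le p(x)+\alpha\max\Big\{1,\frac{p(x)-1}{n-1}\Big\}&&\text{on }Z,\label{G1}\\
(n-1-p(x))\,q(x)&\le(n-1+\alpha)\,p(x)&&\text{in a neighbourhood of }Z.\label{G2}
\end{align}
The exponent $\sigma$ does not appear in them.

\begin{defi}
A map $u\in W^{1,1}_\loc(\Omega;\R^N)$ is a \emph{local minimizer} of $\F$ if $F(\cdot,|Du|)\in L^1_\loc(\Omega)$ and $\F(u,\supp\phi)\le\F(u+\phi,\supp\phi)$ for every $\phi\in W^{1,1}(\Omega;\R^N)$ with compact support in $\Omega$.
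\end{defi}

\begin{thm}\label{main}
Assume \eqref{H1}--\eqref{G2}. If $N\ge2$, assume also that $q(x)<p(x)+\alpha$ at those $x\in Z$ where $p(x)<n$. Then every local minimizer of $\F$ belongs to $C^{1,\gamma}_\loc(\Omega;\R^N)$, with $\gamma=\gamma(n,N,p_0,q_0,\sigma)\in(0,1)$. For locally bounded minimizers, \eqref{G2} is not needed.
\end{thm}

Neither condition can be relaxed, for any value of the parameters.

\begin{thm}\label{sharp}
Let $n\ge2$, $N\ge1$, $\alpha>0$, and let $1<p\le q$ be constants.
\begin{enumerate}
\item[(i)] If $(n-1-p)q>(n-1+\alpha)p$, there are $\Omega$ and $a$ for which $\F$ has a local minimizer that is not locally bounded.
\item[(ii)] If $q>p+\alpha\max\{1,\frac{p-1}{n-1}\}$, there are $\Omega$ and $a$ for which $\F$ has a bounded local minimizer that is not locally Lipschitz continuous.
\end{enumerate}
In both cases $a$ is the $\alpha$-th power of the distance from a closed set. Hence it satisfies \eqref{H2} and lies in $C^{0,\min\{\alpha,1\}}(\Omega)$.
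\end{thm}

Thus, for constant exponents, $\alpha\le 1$ and $N=1$, all local minimizers are of class $C^1$ for all $0\le a\in C^{0,\alpha}$ \emph{if and only if} the inequalities in \eqref{G1} and \eqref{G2} hold. Part (ii) is essentially contained in \cite{BDS}. To our knowledge, the threshold \eqref{G2} and part (i) are new. So are the case of equality in \eqref{G1} for $p>n$, even for $N=1$, and the range $q>p(1+\alpha/n)$, $p>n$, for vector-valued maps or variable exponents.

\begin{rem}
Condition \eqref{RT}, and also $q/p\le1+\alpha/n$, imply all the conditions on the exponents in Theorem \ref{main}. If $p(p+2\alpha)>(n-1)\alpha$ on $Z$, then \eqref{G2} follows from \eqref{G1}. This is always so for $n\le4$ and $\alpha\le1$, so in these dimensions the boundedness assumption of \cite{CM2} is superfluous. For $n=5$ it is not: Theorem \ref{sharp}(i) applies to $\alpha=1$, $p=11/10$ and $q=2<p+\alpha$.
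\end{rem}

\begin{rem}[The case left open]\label{open}
Let $N\ge2$, and let $x_0\in Z$ satisfy $p(x_0)<n$ and $q(x_0)=p(x_0)+\alpha$. We do not know whether $u$ must be regular at $x_0$. Under \eqref{H1}, \eqref{H2} and \eqref{G2} we do prove that $u$ is locally bounded, and that it is of class $C^{1,\gamma}$ near $x_0$ provided that
\begin{equation}\label{dens}
\liminf_{r\to0}r^{p(x_0)-n}\F(u,B_r(x_0))=0 .
\end{equation}
For constant exponents, the singular set is therefore a relatively closed $\Hm^{n-p}$-null subset of $Z$.
\end{rem}

The proof has three ingredients. Boundedness follows from a weighted Sobolev inequality on spheres; the idea of working on spheres is taken from \cite{HS}. A freezing argument, in which both maps are mollified and no higher integrability is needed, then shows that $u$ is regular at any point where its oscillation is small enough on one small ball. Finally we verify this smallness. For $p>n$ we start from a vectorial form of the flattening estimate of \cite[Section 5]{HO26}. We reach the endpoint by observing that $|u-u(x_0)|$ is a subsolution whose Riesz measure is small on small annuli.

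\section{Preliminary results}

The letter $C$ denotes constants that may change from line to line, and $\osc_Bv$ is the essential supremum of $|v(x)-v(x')|$ over $x,x'\in B$.

Since we shall rescale $F$, we consider all integrands
\[
G(z,t)=b_1(z)t^{\hat p(z)}+b_2(z)t^{\hat q(z)},\qquad b_1,b_2\ge0,\quad p_0\le\hat p\le\hat q\le q_0,
\]
with measurable coefficients and exponents. We call $G$ \emph{$K$-admissible} if $K^{-1}\le G(z,1)\le K$. We write $G'=\partial_tG$ and often omit $z$. Then $t\le1+KG(t)$, and
\begin{equation}\label{grow}
p_0G(t)\le tG'(t)\le q_0G(t),\qquad s^{p_0}G(t)\le G(st)\le s^{q_0}G(t)\quad(s\ge1).
\end{equation}
For $\theta\in(0,1]$ we also have
\begin{align}
\eta^{q_0-1}G'(t)\,s&\le q_0\big(\theta\eta^{q_0}G(t)+\theta^{1-q_0}G(s)\big)&&(0\le\eta\le1,\ s,t\ge0),\label{young}\\
f&\le\theta(1+t)+K\theta^{-q_0}\,\frac{G(t)}{t^2}\,f^2&&(0\le f\le t,\ t>0).\label{elem}
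\end{align}
For \eqref{young}, distinguish the cases $s\le\theta\eta t$ and $s>\theta\eta t$. For \eqref{elem}, note that $f>\theta(1+t)$ implies $f/t>\theta$ and $G(t)/t\ge\theta^{q_0-1}/K$.

Let $v$ be a local minimizer for $G$ in an open set $D$. Put $A:=G'(z,|Dv|)/|Dv|$, with $A:=0$ where $Dv=0$. By \eqref{grow}, \eqref{young} and dominated convergence,
\begin{equation}\label{EL}
\int A\,Dv:D\phi\,dz=0
\end{equation}
for every compactly supported $\phi\in W^{1,1}(D;\R^N)$ with $G(\cdot,|D\phi|)\in L^1$. No approximation by smooth maps is involved here.

We shall use the following fact, which is proved by induction. If $b>1$, $\beta>0$, $Y_{j+1}\le Cb^jY_j^{1+\beta}$ and $Y_0\le C^{-1/\beta}b^{-1/\beta^2}$, then $Y_j\le b^{-j/\beta}Y_0$.

We begin with the classical radial truncation for systems (cf.\ \cite{Mei}).

\begin{lem}\label{trunc}
Let $v$ be a local minimizer in $D$ for an admissible $G$. Let $c\in\R^N$, $w:=|v-c|$, $k\ge0$ and $l>0$, and let $\eta:D\to[0,1]$ be Lipschitz with compact support. Then
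\begin{equation}\label{tr1}
\int_{\{k<w<k+l\}}\eta\,\frac{w-k}{w}\,G(|Dv|)\,dz\le\int G'(|Dv|)\min\{(w-k)_+,l\}\,|D\eta|\,dz .
\end{equation}
If $v$ is bounded, then, with $C=C(p_0,q_0)$,
\begin{equation}\label{tr2}
\int_{\{w>k\}}\eta^{q_0}\,\frac{w-k}{w}\,G(|Dv|)\,dz\le C\int_{\{w>k\}}G(w|D\eta|)\,dz .
\end{equation}
If $v$ is continuous, then for every ball $B\Subset D$ and every $e\in\R^N$,
\begin{equation}\label{maxp}
\min_{\overline B}v\cdot e=\min_{\partial B}v\cdot e .
\end{equation}
\end{lem}

\begin{proof}
Put $\chi(t)=\min\{(t-k)_+,l\}$ and $\psi(t)=\chi(t)/t$. The map $\phi=\eta\psi(w)(v-c)$ satisfies $|D\phi|\le C(1+|Dv|)$, so it may be used in \eqref{EL}. We have
\[
Dv:D\big(\psi(w)(v-c)\big)=\psi(w)\big(|Dv|^2-|Dw|^2\big)+\chi'(w)|Dw|^2 .
\]
This is nonnegative. Where $k<w<k+l$ it is at least $\psi(w)|Dv|^2$, because there $\chi'=1\ge\psi$. This gives \eqref{tr1}. For \eqref{tr2}, take $l$ large, replace $\eta$ by $\eta^{q_0}$, and use \eqref{young} with $s=w|D\eta|$.

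Finally, let $m<\min_{\partial B}v\cdot e$. Test \eqref{EL} with $(m-v\cdot e)_+e$, extended by zero outside $B$. Since $A>0$ where $Dv\ne0$, we get $(m-v\cdot e)_+=0$ in $B$, and \eqref{maxp} follows.
\end{proof}

The next lemma is De Giorgi's iteration.

\begin{lem}\label{DG}
Let $w\in W^{1,1}(B_2)$ satisfy, for all $\frac12\le k<l\le1$ and $1\le\rho<R\le2$,
\[
\int_{B_\rho\cap\{w>l\}}|Dw|\,dz\le\frac{K_1}{(l-k)(R-\rho)^{q_0}}\,|B_R\cap\{w>k\}| .
\]
There is $\nu=\nu(n,q_0,K_1)>0$ such that $|B_2\cap\{w>\frac12\}|\le\nu$ implies $w\le1$ in $B_1$.
\end{lem}

\begin{proof}
Put $k_j=1-2^{-j-1}$, $\rho_j=1+2^{-j}$, $Y_j=|B_{\rho_j}\cap\{w>k_j\}|$ and $l_j=(k_j+k_{j+1})/2$. If $\nu\le|B_1|/2$, then $(w-l_j)_+$ vanishes on half of $B_{\rho_{j+1}}$. The Sobolev--Poincar\'e inequality gives
\[
2^{-j}Y_{j+1}^{1-1/n}\le C\int_{B_{\rho_{j+1}}\cap\{w>l_j\}}|Dw|\,dz\le CK_12^{j(q_0+1)}Y_j .
\]
Hence $Y_j\to0$ if $\nu$ is small.
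\end{proof}

\begin{cor}\label{DGv}
Let $v$ be a local minimizer in $B_{2\tau}$ for a $K$-admissible integrand, let $|v-c|\le M$, and let $\delta>0$. There is $\nu=\nu(n,p_0,q_0,K,M,\delta,\tau)>0$ such that
\[
|B_{2\tau}\cap\{|v-c|>\delta/2\}|\le\nu\quad\Longrightarrow\quad|v-c|\le\delta\ \text{ in }B_\tau .
\]
\end{cor}

\begin{proof}
Use \eqref{tr2} at the level $k\delta$. On the set $\{|v-c|>l\delta\}$, the fraction on its left-hand side is at least $l-k$. Since $t\le1+KG(t)$, Lemma \ref{DG} applies to $w(z)=|v(\tau z)-c|/\delta$.
\end{proof}

Condition \eqref{G2} enters only through the following inequality on spheres. Its proof is a variant of Hedberg's argument \cite{Hed}.

\begin{lem}\label{sphere}
Let $m=n-1$, $R\le1$ and $\overline B_R\subset\Omega$. Suppose that \eqref{H1}, \eqref{H2} and the inequality in \eqref{G2} hold in $\overline B_R$. There are $E_*\in(0,1)$ and $C$, depending only on the data and $R$, with the following property. Let $S=\partial B_\rho$ with $R/2\le\rho\le R$, let $0\le f\in W^{1,1}(S)$, and let $g$ be the length of the tangential gradient of $f$. If
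\[
\int_{S\cap\{f>0\}}\big(1+F(x,g)\big)\,d\Hm^m\le E\le E_*,
\]
then
\[
\int_SF(x,f)\,d\Hm^m\le CE^{1+p_0/m}.
\]
\end{lem}

\begin{proof}
We may assume $E>0$. Let $H:=1+F(\cdot,g)$ on $\{f>0\}$ and $H:=0$ elsewhere. Let $M_S$ be the Hardy--Littlewood maximal operator on $S$, and put $\M:=1+(M_S(H^{1/p_0}))^{p_0}$. Since $p_0>1$,
\begin{equation}\label{maxf}
\int_{\{f>0\}}\M\,d\Hm^m\le CE .
\end{equation}

Fix a Lebesgue point $x$ of $f$ with $\M(x)<\infty$, and write $p,q,\M$ for the values at $x$. Put
\[
r_0=C_0E^{1/m},\qquad r_j=2^{-j}r_0,\qquad D_j=S\cap B_{r_j}(x),\qquad t_j=\fint_{D_j}g\,d\Hm^m .
\]
We choose $C_0$, and then $E_*$, so that $\Hm^m(D_0)\ge2E$ and $r_0\le R/4$. Then $f$ vanishes on half of $D_0$, and Poincar\'e's inequality on the caps $D_j$ gives
\begin{equation}\label{tele}
f(x)\le C\sum_{j\ge0}r_jt_j .
\end{equation}

Let $\underline p_j,\underline q_j,\underline a_j$ be the infima of $p(\cdot),q(\cdot),a(\cdot)$ over $D_j$. Almost everywhere on $D_j$ we have $g^{\underline p_j}+\underline a_jg^{\underline q_j}\le CH$. By Jensen's inequality,
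\[
t_j^{\underline p_j}+\underline a_jt_j^{\underline q_j}\le C\Big(\fint_{D_j}H^{1/p_0}\Big)^{p_0}\le C\min\{\M,Er_j^{-m}\}\le C\min\{\M,2^{jm}\}.
\]
In particular $t_j\le Cr_j^{-m}$. The numbers $p-\underline p_j$ and $q-\underline q_j$ lie in $[0,Cr_j^\sigma]$, so $t_j^{p-\underline p_j}+t_j^{q-\underline q_j}\le C$. Therefore
\[
t_j\le C\min\{\M,2^{jm}\}^{1/p},\qquad \underline a_j^{1/q}t_j\le C\M^{1/q}.
\]
By \eqref{tele}, $f(x)\le Cr_0\M^{1/p}$. By \eqref{H2}, $a(x)\le L(\underline a_j+r_j^\alpha)$. So, with $b:=1+\alpha/q$,
\[
a(x)^{1/q}f(x)\le Cr_0\M^{1/q}+Cr_0\sum_{j\ge0}2^{-jb}\min\{\M,2^{jm}\}^{1/p}.
\]

The inequality in \eqref{G2} says exactly that $m/p-b\le m/q$. Let $J\ge0$ be the least integer with $2^{Jm}\ge\M$. Since $b\ge1$, the last sum is at most
\[
\sum_{j<J}2^{j(m/p-b)}+2\cdot2^{J(m/p-b)}\le C2^{Jm/q}\le C\M^{1/q}.
\]
Thus $F(x,f(x))\le Cr_0^{p_0}\M(x)$. Integrating over $\{f>0\}$ and using \eqref{maxf}, we get the assertion.
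\end{proof}

\begin{prop}\label{bdd}
Assume \eqref{H1}, \eqref{H2} and \eqref{G2}. Then every local minimizer $u$ of $\F$ is locally bounded.
\end{prop}

\begin{proof}
Every point is the centre of a ball $B_R$ to which Lemma \ref{sphere} applies. On $Z$ this is our assumption. Near a point where $a>0$ we have $a(x)\le2a(y)$. There \eqref{H2} holds with $\alpha$ replaced by $nq_0$, and for this value the inequality in \eqref{G2} is trivial.

For $k\ge1$ put $k_j=k(2-2^{-j})$, $R_j=\frac R2(1+2^{-j})$, $f_j=(|u|-k_j)_+$, and
\[
E_j:=\frac1{R_j-R_{j+1}}\int_{B_{R_j}\cap\{|u|>k_j\}}\big(1+F(x,|Du|)\big)\,dx .
\]
In \eqref{tr1} let $\eta$ tend to the characteristic function of $B_\rho$ through radial piecewise linear functions, and then let $l\to\infty$ through the integers. For almost every $\rho<R$ we obtain
\begin{equation}\label{flux}
\int_{B_\rho\cap\{|u|>k_j\}}\frac{f_j}{|u|}F(x,|Du|)\,dx\le\int_{\partial B_\rho}F'(x,|Du|)f_j\,d\Hm^m .
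\end{equation}

Suppose that $0<E_j\le E_*$. Choose $\rho\in(R_{j+1},R_j)$ such that \eqref{flux} holds, $f_j\in W^{1,1}(\partial B_\rho)$ with tangential gradient bounded by $|Du|$, and
\[
\int_{\partial B_\rho\cap\{f_j>0\}}\big(1+F(x,|Du|)\big)\,d\Hm^m\le E_j .
\]
Put $\beta=p_0/(mq_0)$. By \eqref{young} with $\theta=E_j^\beta$ and Lemma \ref{sphere}, the right-hand side of \eqref{flux} is at most $CE_j^{1+\beta}$. On $\{|u|>k_{j+1}\}$ we have $f_j/|u|\ge2^{-j-2}$, and so
\[
\int_{B_{R_{j+1}}\cap\{|u|>k_{j+1}\}}F(x,|Du|)\,dx\le C2^jE_j^{1+\beta}.
\]

After decreasing $E_*$, we may assume that $f_j$ vanishes on half of $B_{R_j}$. The Sobolev--Poincar\'e inequality then gives
\[
|B_{R_j}\cap\{|u|>k_{j+1}\}|\le\Big(C2^j\int_{B_{R_j}}|Df_j|\,dx\Big)^{1+1/m}\le CE_j^{1+\beta}.
\]
Hence $E_{j+1}\le C4^jE_j^{1+\beta}$ whenever $E_j\le E_*$, with $C$ independent of $k$. Since $E_0\to0$ as $k\to\infty$, for large $k$ we get $E_j\le4^{-j/\beta}E_0$ for all $j$. Thus $|u|\le2k$ in $B_{R/2}$.
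\end{proof}

Our frozen integrands have the form
\begin{equation}\label{frozen}
\Phi(t)=bt^{\bar p}+(1-b)t^{\bar q},\qquad b\in[0,1],\quad p_0\le\bar p\le\bar q\le q_0 .
\end{equation}
They satisfy $(p_0-1)\Phi'\le t\Phi''\le(q_0-1)\Phi'$ and $t|\Phi'''|\le C\Phi''$. So the results of Diening, Stroffolini and Verde apply to them with uniform constants. Put $V(\xi)=(\Phi'(|\xi|)/|\xi|)^{1/2}\xi$.

\begin{thm}[{\cite[Lemma 5.8 and Theorem 6.4]{DSV}}]\label{DSV}
There are $C$ and $\gamma_1\in(0,1)$, depending only on $n,N,p_0,q_0$, such that every $\R^N$-valued minimizer $h$ of $\int_{B_R}\Phi(|Dh|)\,dz$, with respect to its own boundary values, satisfies
\[
\sup_{B_{R/2}}\Phi(|Dh|)\le C\fint_{B_R}\Phi(|Dh|)\,dz
\]
and, for $\rho\le R$,
\[
\fint_{B_\rho}\big|V(Dh)-(V(Dh))_{B_\rho}\big|^2dz\le C\Big(\frac\rho R\Big)^{2\gamma_1}\fint_{B_R}\Phi(|Dh|)\,dz .
\]
\end{thm}

For matrices $\xi,\xi'$ and $t=|\xi|+|\xi'|>0$, we have the standard inequalities
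\begin{equation}\label{conv}
\frac{\Phi(t)}{t^2}|\xi-\xi'|^2\le C\min\Big\{|V(\xi)-V(\xi')|^2,\ \Phi(|\xi|)-\Phi(|\xi'|)-\frac{\Phi'(|\xi'|)}{|\xi'|}\xi':(\xi-\xi')\Big\}.
\end{equation}
By \eqref{conv} and \eqref{elem}, $V^{-1}$ is uniformly H\"older continuous on bounded sets. Hence there is $\gamma_0=\gamma_0(n,N,p_0,q_0)\in(0,1)$ such that, for a minimizer $h$ in $B_2$, a bound on $\int_{B_2}\Phi(|Dh|)\,dz$ gives a bound on $\|Dh\|_{C^{0,\gamma_0}(B_1)}$.

The following comparison estimate needs no relation between the exponents.

\begin{prop}\label{comp}
There are $\vep_0,\beta,C>0$, depending only on $n,N,p_0,q_0$, with the following property. Let $G$ be admissible in $B_4$, let $\Phi$ be as in \eqref{frozen}, and suppose that, for some $\vep\in(0,\vep_0]$,
\begin{equation}\label{close}
|G(z,t)-\Phi(t)|\le\vep(1+t)^{q_0+1}\qquad(z\in B_4,\ t\ge0).
\end{equation}
If $v$ is a local minimizer for $G$ in $B_4$ and $|v|\le1$, then there is a map $h$ with
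\[
\|h\|_{C^{1,\gamma_0}(B_1)}\le C,\qquad\|v-h\|_{L^1(B_1)}\le C\vep^\beta .
\]
\end{prop}

\begin{proof}
Define $s$ by $\vep=s^{(n+1)(q_0+1)+1}$, and put $T=s^{-n-1}$ and $\Lambda=(2q_0)^{1/(p_0-1)}$. By \eqref{close},
\begin{equation}\label{close2}
|G(z,t)-\Phi(t)|\le Cs\qquad\text{for }t\le\Lambda T .
\end{equation}
We take $\vep_0$ so small that $s\le1/8$ and that this $Cs$ is at most $1/2$. Then $G$ is $2$-admissible. Put $g:=G(\cdot,|Dv|)$. By \eqref{tr2} with $k=0$, $\int_{B_3}g\,dz\le C$. Averaging over the radius, we find $\rho\in[2,5/2]$ with
\begin{equation}\label{layer}
\int_{B_{\rho+4s}\setminus B_{\rho-s}}g\,dz\le Cs .
\end{equation}

\emph{A Jensen inequality.} Let $\pi$ be a probability measure on $B_4$ and let $f\ge0$. We claim that
\begin{equation}\label{jensen}
0\le t_0\le\min\Big\{T,\int f\,d\pi\Big\}\quad\Longrightarrow\quad\Phi(t_0)\le\int G(z,f(z))\,d\pi(z)+Cs .
\end{equation}
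Let $\ell$ be the tangent line to $\Phi$ at $t_0$. For $t\le\Lambda T$ we have $\ell(t)\le\Phi(t)\le G(z,t)+Cs$. For $t\ge\Lambda T$, convexity, \eqref{close2} and \eqref{grow} give
\[
G(z,t)\ge t\,\frac{G(z,\Lambda T)}{\Lambda T}\ge t\,\frac{\Phi(\Lambda T)}{2\Lambda T}\ge t\,\Phi'(T)\ge\ell(t).
\]
Since $\ell$ is affine and nondecreasing, \eqref{jensen} follows.

Write $f_s=f*\zeta_s$, where $\zeta_s$ is a standard mollifier supported in $B_s$, and put $f_{ss}=(f_s)_s$. Since $|v|\le1$, the quantities $|Dv_s|$, $|Dv_{ss}|$ and $|v-v_{ss}|/s$ are at most $C/s$, which is at most $T$ if $\vep_0$ is small. Moreover, for almost every $z$,
\[
\frac{|v(z)-v_{ss}(z)|}{2s}\le\int_0^1\!\!\int|Dv(z-\theta y)|\,(\zeta_s*\zeta_s)(y)\,dy\,d\theta .
\]
Let $\tilde g$ be the same double average of $g$. Then \eqref{jensen} gives, almost everywhere in $B_3$,
\begin{equation}\label{three}
\Phi(|Dv_s|)\le g_s+Cs,\qquad\Phi(|Dv_{ss}|)\le g_{ss}+Cs,\qquad\Phi\Big(\frac{|v-v_{ss}|}{2s}\Big)\le\tilde g+Cs .
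\end{equation}

\emph{The competitor.} Let $h$ minimize $\int_{B_\rho}\Phi(|Dh|)\,dz$ with boundary values $v_s$, and put $h=v_s$ outside $B_\rho$. By minimality and \eqref{three}, $\int_{B_{\rho+3s}}\Phi(|Dh|)\,dz\le C$. Hence $|Dh_s|\le Cs^{-n}\le T$ in $B_{\rho+2s}$, if $\vep_0$ is small.

Let $\eta$ be the radial piecewise linear function that equals $1$ in $B_{\rho+s}$ and $0$ outside $B_{\rho+2s}$. Put $w=\eta h_s+(1-\eta)v$. In the layer $\mathcal L=B_{\rho+2s}\setminus B_{\rho+s}$ we have $h_s=v_{ss}$. So \eqref{close2}, \eqref{three} and \eqref{layer} yield
\[
\int_{\mathcal L}G(|Dw|)\,dz\le C\int_{\mathcal L}(g+g_{ss}+\tilde g+s)\,dz\le Cs .
\]
By \eqref{close2}, Jensen's inequality, \eqref{three} and \eqref{layer},
\[
\int_{B_{\rho+s}}G(|Dh_s|)\,dz\le\int_{B_{\rho+2s}}\Phi(|Dh|)\,dz+Cs\le\int_{B_\rho}\Phi(|Dh|)\,dz+Cs .
\]
Using \eqref{three} once more, and then the minimality of $v$, we conclude that
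\[
\int_{B_\rho}\Phi(|Dv_s|)\,dz\le\int_{B_{\rho+2s}}g\,dz+Cs\le\int_{B_{\rho+2s}}G(|Dw|)\,dz+Cs\le\int_{B_\rho}\Phi(|Dh|)\,dz+Cs .
\]

\emph{Conclusion.} Integrate \eqref{conv} with $\xi=Dv_s$ and $\xi'=Dh$. The linear term vanishes by the Euler--Lagrange equation of $h$. Then \eqref{elem} with $\theta=s^{1/(q_0+1)}$ gives $\|Dv_s-Dh\|_{L^1(B_\rho)}\le Cs^{1/(q_0+1)}$. Since $v_s=h$ on $\partial B_\rho$ and $\|v-v_s\|_{L^1(B_\rho)}\le Cs$, the estimate for $v-h$ follows. It also bounds $\|h\|_{L^1(B_1)}$, and the bound for $Dh$ comes from Theorem \ref{DSV}.
\end{proof}

\begin{cor}\label{decay}
In the situation of Proposition \ref{comp}, for $0<t\le1$,
\begin{equation}\label{aff}
\inf_{\ell\text{ affine}}\fint_{B_t}|v-\ell|\,dz\le C\big(t^{1+\gamma_0}+t^{-n}\vep^\beta\big).
\end{equation}
Moreover, there is $c_1=c_1(n,N,p_0,q_0)$ such that for each $\tau\in(0,1/8]$ one can find $\vep_1=\vep_1(n,N,p_0,q_0,\tau)\in(0,\vep_0]$ for which
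\begin{equation}\label{oscd}
\vep\le\vep_1\quad\Longrightarrow\quad\osc_{B_{4\tau}}v\le c_1\tau .
\end{equation}
\end{cor}

\begin{proof}
For \eqref{aff}, take the Taylor polynomial of $h$ at $0$. Next, $|h-h(0)|\le c\tau$ in $B_{8\tau}$, with $c=c(n,N,p_0,q_0)$. So the set $B_{8\tau}\cap\{|v-h(0)|>(c+1)\tau\}$ has measure at most $C\vep^\beta/\tau$. If $\vep$ is small, Corollary \ref{DGv} gives $|v-h(0)|\le2(c+1)\tau$ in $B_{4\tau}$.
\end{proof}

The last lemma, a form of Moser's logarithmic estimate, is needed only when equality holds in \eqref{G1}.

\begin{lem}\label{log}
Let $v$ be a local minimizer in $D$ for an admissible $G$, and suppose that $w:=|v|\le M$, where $M\ge1$. Then the distribution $\mu_v:=\operatorname{div}(A\,Dw)$ is a nonnegative Radon measure in $D$, and for every open $U\subset D$,
\begin{equation}\label{tang}
\int_UA\big(|Dv|^2-|Dw|^2\big)\,dz\le M\mu_v(U).
\end{equation}
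If $\eta\in C_0^\infty(U)$, $0\le\eta\le1$, $\delta\in(0,1]$ and $\bar p\in[p_0,q_0]$, then, with $C=C(p_0,q_0)$,
\begin{equation}\label{logest}
\int\eta^{q_0}\frac{G(|Dv|)}{(w+\delta)^{\bar p}}\,dz\le C\int\frac{G((w+\delta)|D\eta|)}{(w+\delta)^{\bar p}}\,dz+CM\delta^{-\bar p}\mu_v(U).
\end{equation}
If $N=1$ and $v\ge0$, then $\mu_v=0$.
\end{lem}

\begin{proof}
Let $\phi\ge0$ be a bounded Sobolev function with compact support and $G(\cdot,|D\phi|)\in L^1$. Put $w_t=(t^2+w^2)^{1/2}$ for $t>0$. Testing \eqref{EL} with $\phi v/w_t$ gives
\[
-\int A\,Dw_t\cdot D\phi\,dz=\int\phi A\,\frac{|Dv|^2-|Dw_t|^2}{w_t}\,dz\ge\frac1{M+t}\int\phi A\big(|Dv|^2-|Dw|^2\big)\,dz .
\]
Letting $t\to0$ and using dominated convergence, we get
\[
I(\phi):=-\int A\,Dw\cdot D\phi\,dz\ge\frac1M\int\phi A\big(|Dv|^2-|Dw|^2\big)\,dz\ge0 .
\]
This shows that $\mu_v$ is a nonnegative measure, and it proves \eqref{tang}.

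It also shows that $I$ is monotone. Comparing $\phi$ with a multiple of a smooth cut-off function, we see that $I(\phi)\le\|\phi\|_\infty\,\mu_v(U)$ if $\supp\phi\subset U$. For $\phi=\eta^{q_0}(w+\delta)^{1-\bar p}$ this yields
\[
(\bar p-1)\int\eta^{q_0}\frac{A|Dw|^2}{(w+\delta)^{\bar p}}\,dz\le q_0\int\eta^{q_0-1}\frac{G'(|Dv|)(w+\delta)|D\eta|}{(w+\delta)^{\bar p}}\,dz+\delta^{1-\bar p}\mu_v(U).
\]
By \eqref{tang}, we may replace $|Dw|^2$ on the left by $|Dv|^2$ at the cost of $CM\delta^{-\bar p}\mu_v(U)$. Then \eqref{young} gives \eqref{logest}. The last assertion is \eqref{EL}.
\end{proof}

\section{Proof of the main theorem}

By Proposition \ref{bdd} we may assume that $u$ is locally bounded, and \eqref{G2} will not be used again. Put
\[
\lambda(y,r):=1+\frac1r\osc_{B_{4r}(y)}u .
\]
In \textbf{Part 1} we show that $u$ is of class $C^{1,\gamma}$ near $x_0$ if $a(x_0)>0$, or if
\begin{equation}\label{crit}
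a(x_0)=0\quad\text{and}\quad\liminf_{r\to0}r^\alpha\lambda(x_0,r)^{q(x_0)-p(x_0)}=0 .
\end{equation}
In \textbf{Part 2} we verify \eqref{crit} at every point of $Z$.

\medskip\noindent\textbf{Part 1.}
With $\beta$ and $\gamma_0$ from Proposition \ref{comp}, put
\[
\theta:=\frac{\beta\sigma}{2(n+1+\gamma_0)},\qquad\gamma:=\frac{\theta\gamma_0}{2(1+\theta)},\qquad\delta:=\min\Big\{\frac\sigma{4q_0},\frac\alpha{q_0},\frac{\theta\gamma_0}4\Big\}.
\]
Fix $\tau\in(0,1/8]$ with $1+c_1\le\tau^{-\delta}$, and let $\vep_1$ be as in \eqref{oscd}.

Let $y$ be close to $x_0$, and let $r$ be so small that $\lambda:=\lambda(y,r)\le r^{-2}$. Set
\[
v(z)=\frac{u(y+rz)-(u)_{B_{4r}(y)}}{r\lambda},\qquad G(z,t)=\frac{F(y+rz,\lambda t)}{F(y,\lambda)},\qquad\Phi=G(0,\cdot).
\]
Then $v$ is a local minimizer for $G$ in $B_4$, $|v|\le1$, and $\Phi$ has the form \eqref{frozen}. For $x\in B_{4r}(y)$ we have
\[
|\lambda^{p(x)-p(y)}-1|\le Cr^{\sigma/2},\qquad|t^{p(x)}-t^{p(y)}|\le Cr^\sigma(1+t)^{q_0+1},
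\]
and the same holds for $q$. Therefore \eqref{close} holds with
\[
\vep=\vep(y,r):=C\Big(r^{\sigma/2}+\frac{\lambda^{q(y)-p(y)}}{1+a(y)\lambda^{q(y)-p(y)}}\,\osc_{B_{4r}(y)}a\Big).
\]
By \eqref{oscd},
\begin{equation}\label{step}
\vep(y,r)\le\vep_1\quad\Longrightarrow\quad\lambda(y,\tau r)\le1+c_1\lambda(y,r)\le\tau^{-\delta}\lambda(y,r).
\end{equation}
We also note that $\lambda(y,r')\le\tau^{-1}\lambda(y,r)$ for $\tau r\le r'\le r$.

We first iterate \eqref{step} at $x_0$. If $a(x_0)>0$, then $\vep(x_0,r)\le C(r^{\sigma/2}+r^\sigma/a(x_0))\le\vep_1$ for all small $r$. If $a(x_0)=0$, then \eqref{H2} gives
\[
\vep(x_0,r)\le C\big(r^{\sigma/2}+r^\alpha\lambda(x_0,r)^{q(x_0)-p(x_0)}\big).
\]
By \eqref{crit}, the right-hand side is at most $\vep_1$ for some arbitrarily small $r$. By \eqref{step} and $\delta q_0\le\alpha$, it then does not increase when $r$ is replaced by $\tau r$. In both cases \eqref{step} can be iterated, and $\lambda(x_0,r)\le Cr^{-\delta}$ for all small $r$.

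Next we pass to nearby points. If $\lambda(y,r)\le r^{-2\delta}$, then
\[
\vep(y,r)\le C(r^{\sigma/2}+r^{\sigma-2\delta q_0})\le Cr^{\sigma/2}.
\]
Choose $r_1$ so small that this bound is at most $\vep_1$ for $r\le r_1$, and that
\[
\lambda(y,r_1)\le2\lambda(x_0,2r_1)\le r_1^{-2\delta}\qquad\text{for all }y\in B_{r_1}(x_0).
\]
By \eqref{step} and induction, $\lambda(y,\tau^jr_1)\le(\tau^jr_1)^{-2\delta}$ for all $j$. Consequently,
\[
\lambda(y,r)\le Cr^{-2\delta}\quad\text{and}\quad\vep(y,r)\le Cr^{\sigma/2}\qquad\text{for }y\in B_{r_1}(x_0),\ r\le r_1 .
\]

Finally, apply \eqref{aff} with $t=r^\theta$, for $r$ small. With $\varrho=r^{1+\theta}$ we obtain
\[
\inf_{\ell\text{ affine}}\fint_{B_\varrho(y)}|u-\ell|\,dx\le Cr^{1-2\delta}\big(r^{\theta(1+\gamma_0)}+r^{\beta\sigma/2-n\theta}\big)\le C\varrho^{1+\gamma},
\]
uniformly for $y\in B_{r_1}(x_0)$. By Campanato's characterization of $C^{1,\gamma}$ through approximation by affine maps \cite{Cam}, $u$ is of class $C^{1,\gamma}$ near $x_0$.

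\medskip\noindent\textbf{Part 2.}
Let $x_0\in Z$. We may assume that $x_0=0$. Put
\[
\bar p=p(0),\qquad\bar q=q(0),\qquad\kappa=\min\Big\{1,\frac{n-1}{\bar p-1}\Big\},\qquad\omega(r)=\osc_{B_r}u .
\]
Then \eqref{G1} says that $\kappa(\bar q-\bar p)\le\alpha$. Let $p_1:=1$ if $\bar p\le n$, and $p_1:=(n+\bar p)/2$ if $\bar p>n$. We claim that, for small $r$,
\begin{equation}\label{hold}
\omega(r)\le Cr^{1-\kappa}.
\end{equation}

If $\bar p\le n$, this is just boundedness. Let $\bar p>n$. Then $u$ is of class $W^{1,p_1}$ near $0$, hence continuous, and we may assume that $u(0)=0$ and $\omega(r)>0$. Use \eqref{tr1} with $c=0$, $k=0$, $l=2\omega(r)$ and a fixed $\eta$ equal to $1$ near $0$. Since $Du=0$ almost everywhere on $\{u=0\}$, this gives
\begin{equation}\label{flat}
\F(u,B_r)\le C\omega(r).
\end{equation}
Put $X=\omega(r)/r$ and $\underline p=\inf_{B_r}p$, so that $\underline p\ge p_1$ for small $r$. By Morrey's inequality and \eqref{flat},
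\[
X^{\underline p}\le C\fint_{B_r}|Du|^{\underline p}\,dx\le C(1+r^{1-n}X).
\]
Hence $X\le Cr^{-(n-1)/(\underline p-1)}\le Cr^{-\kappa}$, because $0\le\bar p-\underline p\le Cr^\sigma$. This proves \eqref{hold}.

By \eqref{hold}, $\lambda(0,r)\le Cr^{-\kappa}$. So \eqref{crit} holds if $\kappa(\bar q-\bar p)<\alpha$. From now on let $\kappa(\bar q-\bar p)=\alpha$. Then \eqref{crit} follows once we show that
\begin{equation}\label{goal}
\liminf_{r\to0}r^{\kappa-1}\omega(r)=0 .
\end{equation}

The map $v_r(z):=r^{\kappa-1}u(rz)$ is a local minimizer in $B_4$ for
\[
G_r(z,t):=r^{\kappa\bar p}F(rz,r^{-\kappa}t)=r^{\kappa(\bar p-p(rz))}\,t^{p(rz)}+a(rz)\,r^{\kappa(\bar p-q(rz))}\,t^{q(rz)} .
\]
By \eqref{hold}, $|v_r|\le M$ in $B_4$, for some $M\ge1$ independent of $r$. We also take $M\ge\osc_{B_4}v_r$. As $r\to0$, the first coefficient of $G_r$ tends to $1$ and the exponents tend to $\bar p$ and $\bar q$, uniformly in $B_4$. The second coefficient stays bounded, since $a(rz)\le Cr^\alpha$. So $G_r$ is $K$-admissible with $K$ independent of $r$. Moreover, for each $\delta\in(0,1)$ there is $r(\delta)>0$ such that
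\begin{equation}\label{Gr}
C^{-1}s^{\bar p}\le G_r(z,s)\le Cs^{\bar p},\qquad G_r(z,st)\ge C^{-1}s^{\bar p}(t^{p_1}-1)
\end{equation}
for $r\le r(\delta)$, $\delta\le s\le M+1$ and $t\ge0$, where $C$ does not depend on $\delta$ or $r$.

Let $U'\Subset U\subset B_4$ be fixed open sets, and let $v$ be any local minimizer for $G_r$ with $|v|\le M$. By \eqref{logest} and \eqref{Gr},
\begin{equation}\label{log2}
\int_{U'}\big|D\log(|v|+\delta)\big|^{p_1}dz\le C+C\delta^{-\bar p}\mu_v(U)\qquad(r\le r(\delta)),
\end{equation}
again with $C$ independent of $\delta$ and $r$. We now distinguish three cases.

\medskip\noindent\textbf{Case 1:} \emph{$\bar p\le n$ and \eqref{dens} holds.} Note that \eqref{dens} is automatic if $\bar p=n$. Here $\kappa=1$, and along a sequence $r\to0$,
\[
\int_{B_2}G_r(|Dv_r|)\,dz=r^{\bar p-n}\F(u,B_{2r})\to0 .
\]
Hence $\|Dv_r\|_{L^1(B_2)}\to0$, and $v_r-(v_r)_{B_2}\to0$ in $L^1(B_2)$. Corollary \ref{DGv} gives $\osc_{B_1}v_r\to0$, which is \eqref{goal}. This also proves the regularity assertion of Remark \ref{open}.

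\medskip\noindent\textbf{Case 2:} \emph{$\bar p<n$.} By the hypothesis of the theorem, $N=1$. We use the classical argument of De Giorgi and Moser. Suppose that $\omega(r)\downarrow\omega_0>0$ as $r\to0$.

For each $r$, one of the functions $v_r-\inf_{B_4}v_r$ and $\sup_{B_4}v_r-v_r$ is at least $\omega_0/2$ on half of $B_2$. Call it $v$. Then $0\le v\le M$ and $\mu_v=0$. Let $\delta<\min\{1,\omega_0/4\}$ and $r\le r(\delta)$. The function $(\log\frac{\omega_0}{2(v+\delta)})_+$ vanishes on half of $B_2$. So \eqref{log2} and Poincar\'e's inequality give
\[
|B_2\cap\{v<\delta\}|\le\frac C{\log(\omega_0/(4\delta))} .
\]

The function $w=\frac32-v/\delta$ satisfies $w\le\frac32$. It is a local minimizer for $\tilde G(z,t)=\delta^{-\bar p}G_r(z,\delta t)$, and by \eqref{Gr} this integrand is $C$-admissible. Testing \eqref{EL} with $\eta^{q_0}(w-k)_+$ and using \eqref{young}, we get
\[
\int_{\{w>k\}}\eta^{q_0}\tilde G(|Dw|)\,dz\le C\int\tilde G\big((w-k)_+|D\eta|\big)\,dz .
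\]
So Lemma \ref{DG} applies to $w$, with $K_1$ independent of $\delta$ and $r$. Since $\{w>\frac12\}=\{v<\delta\}$, we can fix $\delta$ so small that $w\le1$ in $B_1$, that is, $v\ge\delta/2$ in $B_1$. Thus $\omega(r)\le\omega(4r)-\delta/2$ for all $r\le r(\delta)$. Letting $r\to0$ gives a contradiction, and \eqref{goal} follows.

\medskip\noindent\textbf{Case 3:} \emph{$\bar p>n$.} Now $\kappa(\bar p-1)=n-1$. By \eqref{flat} and \eqref{hold},
\[
\int_{B_4}G_r(|Dv_r|)\,dz=r^{\kappa\bar p-n}\F(u,B_{4r})\le C .
\]
So the maps $v_r$ are bounded in $W^{1,p_1}(B_4)$. Along a sequence $r\to0$ they converge uniformly to a continuous map $v_0$.

Let $A$ and $A_r$ be the coefficients in \eqref{EL} that belong to $u$ and $v_r$. Then
\[
(A_rD|v_r|)(z)=r^{n-1}(A\,D|u|)(rz),\qquad\text{and therefore}\qquad\mu_{v_r}(U)=\mu_u(rU).
\]
Take $U=\{\frac14<|z|<4\}$ and $U'=\{\frac12<|z|<2\}$. Since $\mu_u$ is a finite measure near $0$,
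\begin{equation}\label{small}
\mu_{v_r}(U)\le\mu_u(B_{4r}\setminus\{0\})\to0\qquad\text{as }r\to0 .
\end{equation}
The annulus $U'$ is connected and $p_1>n$. So \eqref{log2}, \eqref{small} and Morrey's inequality give
\[
\sup_{U'}(|v_0|+\delta)\le C\inf_{U'}(|v_0|+\delta)
\]
for every $\delta\in(0,1)$, with $C$ independent of $\delta$. Hence either $v_0\equiv0$ in $U'$, or $\inf_{U'}|v_0|>0$.

Suppose that the second alternative holds, and put $f_r=(|Dv_r|^2-|D|v_r||^2)^{1/2}$. By \eqref{elem} and \eqref{tang}, for every $\theta\in(0,1]$,
\[
\int_{U'}f_r\,dz\le C\theta+C\theta^{-q_0}\mu_{v_r}(U).
\]
So $f_r\to0$ in $L^1(U')$. Since $|D(v_r/|v_r|)|=f_r/|v_r|$, the map $v_0/|v_0|$ equals a constant unit vector $e$ in $U'$. Then $v_r\cdot e>0$ on $\partial B_1$ for small $r$ in our sequence. This contradicts \eqref{maxp}, because $v_r(0)=0$.

Thus $v_0=0$ on $\partial B_1$. By \eqref{maxp}, $\sup_{B_1}|v_r|\le\max_{\partial B_1}|v_r|\to0$. This is \eqref{goal}, and Theorem \ref{main} is proved. \qed

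\section{Sharpness of the conditions}

In this section we prove Theorem \ref{sharp}. It suffices to treat $N=1$, since $(u,0,\dots,0)$ is a local minimizer whenever $u$ is.

Write $x=(x',x_n)$, and let $\Omega=\{|x'|<2,\ |x_n|<1\}$. In each case we construct an open set $O\subset\R^n$ and a function $g\in W^{1,p}(\Omega)$ with $Dg=0$ in $O\cap\Omega$. We put $a:=\dist(\cdot,\R^n\setminus O)^\alpha$. For $T\ge1$, let $u$ be the minimizer of $\F(\cdot,\Omega)$ in $Tg+W^{1,p}_0(\Omega)$, which exists by the direct method. It is a local minimizer, and
\begin{equation}\label{en}
\int_\Omega a|Du|^q\,dx\le\F(Tg,\Omega)=CT^p .
\end{equation}
If $|g|\le1$, then $|u|\le T$ by truncation.

\medskip\noindent\emph{Proof of Theorem \ref{sharp}(i).}
By assumption, there is $b$ with
\[
\frac{n-1+\alpha}q<b<\frac{n-1-p}p .
\]
Put $r_k=4^{-k}$ and $O=\bigcup_{k\ge1}\{r_k<|x'|<2r_k\}$. Let $g$ be the continuous function of $|x'|>0$ that equals $r_k^{-b}$ on $[r_k,2r_k]$, is affine between these intervals, and is constant for $|x'|\ge r_1$. Then $|Dg|\le C|x'|^{-b-1}$. Since $(b+1)p<n-1$, we have $g\in W^{1,p}(\Omega)$.

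Take $T=1$. For $x'$ in the annulus $R_k=\{\frac54r_k<|x'|<\frac74r_k\}$ we have $a\ge(r_k/4)^\alpha$, and $u(x',\pm1)=r_k^{-b}$ for almost all such $x'$. Integrating along vertical lines and using \eqref{en}, we get
\[
\fint_{R_k}\sup_{|t|<1}\big|u(x',t)-r_k^{-b}\big|^q\,dx'\le Cr_k^{1-n-\alpha}=o(r_k^{-bq}).
\]
So, for large $k$, $u\ge r_k^{-b}/2$ on the vertical lines over at least half of $R_k$. Thus $u$ is essentially unbounded near every point of the axis $\{x'=0\}$. \qed

\medskip\noindent\emph{Proof of Theorem \ref{sharp}(ii).}
The geometry is that of \cite{BDS}. We include the argument because we need an irregular minimizer, not only a Lavrentiev gap. For $0<d<k$, a product of self-similar Cantor sets gives a compact set $\Sigma\subset\{|y|\le\frac12\}\subset\R^k$, carrying a probability measure $\nu$, such that, with $\rho:=\dist(\cdot,\Sigma)$,
\[
\nu(B_t(y))\le Ct^d,\qquad|\{\rho\le t\}|\le Ct^{k-d}\qquad(y\in\R^k,\ 0<t\le3).
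\]
In particular, $\rho^{-s}$ is locally integrable for $s<k-d$.

\medskip\noindent\textbf{Case 1:} $p<n$. Take $k=n-1$, and choose $d>0$ with $p<n-d<q-\alpha$. Let
\[
O=\{|x_n|>\rho(x')\},\qquad g(x)=\max\{-1,\min\{1,x_n/\rho(x')\}\}.
\]
The function $g$ is locally Lipschitz outside $\Sigma\times\{0\}$, a set that almost every line parallel to an axis misses. Moreover, $\int_\Omega|Dg|^p\,dx\le C\int_{|x'|<2}\rho^{1-p}\,dx'<\infty$. So $g\in W^{1,p}(\Omega)$. For $0<|t|\le1$ put
\[
\bar u(t):=\int\fint_{|z|<1/2}u(y+tz,t)\,dz\,d\nu(y).
\]
This is the average of $u(\cdot,t)$ with respect to a probability density that is at most $C|t|^{d-n+1}$. On the support of this density, $\rho(x')\le|t|/2$ and hence $a(x',t)\ge(|t|/4)^\alpha$. Therefore $\bar u(\pm1)=\pm T$, the function $\bar u$ is absolutely continuous away from $0$, and by Jensen's inequality
\[
|\bar u'(t)|^q\le C|t|^{-(n-1-d+\alpha)}\int a|Du|^q(x',t)\,dx'.
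\]
Since $n-1-d+\alpha<q-1$, H\"older's inequality and \eqref{en} give $\int_{-1}^1|\bar u'|\,dt\le CT^{p/q}$. If $u$ were continuous, $\bar u$ would extend continuously to $0$, and then $2T\le CT^{p/q}$. This is false for large $T$.

\medskip\noindent\textbf{Case 2:} $p\ge n$. Take $k=1$. By assumption, there is $d$ with
\[
\frac{p-n}{p-1}<d<1-\frac{n-1+\alpha}{q-1}.
\]
Let $\psi(t)=\nu((-\infty,t])$, let $\zeta$ be a mollifier supported in $(-1,1)$, and put
\[
O=\{|x'|<\rho(x_n)\},\qquad g(x)=\int\psi(x_n-|x'|s)\,\zeta(s)\,ds .
\]
Then $g$ is continuous, $0\le g\le1$, $Dg=0$ in $O$, and $|Dg|\le C|x'|^{d-1}$. Hence
\[
\int_\Omega|Dg|^p\,dx\le C\int_0^2r^{(d-1)p}\,r^{1-d}\,r^{n-2}\,dr<\infty,
\]
because $(1-d)(p-1)<n-1$. So $g\in W^{1,p}(\Omega)$. Put
\[
\bar u(t):=\fint_{|z|<1/2}u(\rho(t)z,t)\,dz .
\]
Then $\bar u(1)-\bar u(-1)=T$. As before, $\bar u$ is absolutely continuous away from $\Sigma$, and
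\[
|\bar u'(t)|^q\le C\rho(t)^{-(n-1+\alpha)}\int a|Du|^q(x',t)\,dx'.
\]
Since $(n-1+\alpha)/(q-1)<1-d$, we get $\int_{[-1,1]\setminus\Sigma}|\bar u'|\,dt\le CT^{p/q}$. If $u$ were locally Lipschitz, $\bar u$ would be absolutely continuous on $[-1,1]$. As $|\Sigma|=0$, this would give $T\le CT^{p/q}$, which is false for large $T$. \qed

\end{document}
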